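# Locally compact quantum groups from real simple Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $0<q<1$ we construct unimodular locally compact quantum groups that are $q$-deformations of $PGL(n,\mathbb R)$, $SL(2n+1,\mathbb R)$, $SL(n,\mathbb H)$, $SO(2n,1)$, $Spin(2n+1,1)$ and $E_{6(-26)}$. More generally, we quantize every real form of a simply connected or adjoint simple complex group as a measured quantum groupoid with finite base. In each case the quantized coordinate algebra acts faithfully by affiliated operators, and the analytic coproduct extends the algebraic one.

## 1. Introduction

### Known results

Groenevelt [Gr] showed that certain tensor products of $U_q(\mathfrak{su}(1,1))$-representations can be decomposed once non-classical summands are added. These summands come from the Koelink–Kustermans quantum group. The question behind this subject is whether that quantum group has analogues for other real groups. The survey [FY] calls the operator-algebraic quantization of groups such as $SL(n,\mathbb R)$ and $SU(p,q)$ "perhaps the biggest gap" in the theory.

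The best previous results are these.

* Compact and complex semisimple groups have $q$-deformations [LS, PW].
* Quantum $SU(1,1)$ does not exist in the naive sense [Wo]. Following Korogodsky's idea, Koelink and Kustermans [KK] quantized its normalizer in $SL(2,\mathbb C)$.
* De Commer [DC1] recovered that example from an action of $SU_q(2)$ on a type I factor, using explicit $q$-series. He proposed the method in higher rank, where he expected quantum groupoids [DC2], and determined the von Neumann algebras of the relevant homogeneous spaces [DC3].
* For $|q|=1$, the totally positive *semigroup* of $SL(n,\mathbb R)$ was quantized in [DSSV]. The other split classical types are treated, through their Borel parts, in [DJM].
* For all real forms, [DC4] quantizes the group C\*-algebra by means of coideals. This does not give a quantum group.

For real $q$, I know of no earlier locally compact quantum group of Drinfeld–Jimbo type for a noncompact, absolutely simple real group outside type $A_1$.

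### The coordinate algebras

Let $G$ be a simple complex group, simply connected or adjoint. Let $U$ be its compact form and $\mathbb T$ a maximal torus. The character lattice $\Lambda$ is the weight lattice $P$ or the root lattice $Q$. Every real form of $G$ is isomorphic to
$$G_{\mathbb R}=\{g\in G:\tau(g)^*\epsilon g=\epsilon\},$$
where $\tau$ is a diagram automorphism with $\tau^2=1$, and $\epsilon\in\mathbb T$ has $\epsilon\tau(\epsilon)$ central.

Let $V,V'$ range over finite-dimensional unitary $U_q(\mathfrak g)$-modules with weights in $\Lambda$. A *matrix* over an algebra $\mathcal A$ is a family $m^V\in\operatorname{End}(V)\otimes\mathcal A$ natural in $V$. Its entries are written $m(\xi,\eta)$, and $\tau(m)^V$ is its value on the $\tau$-twist of $V$. The Hopf algebra $\mathcal O=\mathcal O_q(G)$ is spanned by the entries of the universal matrix $u$.

Since $\tau$ permutes a basis of $\Lambda$, the sublattice $L=(1-\tau)\Lambda$ is a direct summand. Fix a projection $p:\Lambda\to L$ and put
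$$\chi(\mu,\nu)=q^{((p\mu,\nu)-(\mu,p\nu))/2}.$$
Let $\chi$ act diagonally on $V\otimes V'$. The multiparameter twist $\mathcal O^\chi$ [Re] is the coalgebra $\mathcal O$ with product $u_1\cdot u_2=\chi\,u^{V\otimes V'}\chi^{-1}$. If $\tau=1$, then $\mathcal O^\chi=\mathcal O$.

One has $\chi(\tau\mu,\tau\nu)=\chi(\mu,\nu)^{-1}$. So if $\epsilon'\in\mathbb T$ and $\epsilon'\tau(\epsilon')=\epsilon\tau(\epsilon)$, the relation
$$\tau(u)^*\epsilon u=\epsilon'$$
defines an involution on $\mathcal O^\chi$. Call this $*$-algebra $\mathcal O_{\epsilon,\epsilon'}$. The coproduct is a $*$-homomorphism $\mathcal O_{\epsilon,\epsilon''}\to\mathcal O_{\epsilon,\epsilon'}\otimes\mathcal O_{\epsilon',\epsilon''}$. In particular $\mathcal O_{\epsilon,\epsilon}$ is a Hopf $*$-algebra. At $q=1$ it is the algebra of regular functions on $G_{\mathbb R}$.

Let $u_0$ be the entry of $u$ on $V_{2\rho}$ in the lowest-weight row and highest-weight column.

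### New results

**Theorem A.** For every $G_{\mathbb R}$ and $0<q<1$ there exist:

* a finite set $X$, and elements $\epsilon_x\in\mathbb T$ of the form $\tau(v)^{-1}\epsilon v$ with $v\in U$, each therefore defining a real form isomorphic to $G_{\mathbb R}$;
* a von Neumann algebra $M\subset\mathbb B(\mathcal F)$ with commuting partitions of unity $(\ell_x)_{x\in X}$ and $(r_y)_{y\in X}$ by projections, with all $\ell_xr_y\ne0$;
* an injective normal coassociative $*$-homomorphism $\Delta:M\to M\bar\otimes M$ with $\Delta(\ell_xr_z)=\sum_y\ell_xr_y\otimes\ell_yr_z$.

They have the following properties.

1. There is a normal semifinite faithful weight $\varphi$, whose centralizer contains the $\ell_x$ and $r_y$, such that for $m\ge0$ with $\varphi(m)<\infty$,
$$(\iota\otimes\varphi)\Delta(m)=\sum_x\varphi(\ell_xm\ell_x)\ell_x,\qquad(\varphi\otimes\iota)\Delta(m)=\sum_y\varphi(r_ymr_y)r_y .$$
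If $G_{\mathbb R}$ is noncompact, then $\varphi(1)=\infty$.
2. There is a representation $\pi_0$ of $\mathcal O^\chi$ on a dense subspace $\mathcal F^0=\bigoplus\ell_xr_y\mathcal F^0$. On each summand it is a faithful $*$-representation of $\mathcal O_{\epsilon_x,\epsilon_y}$.
3. Each $\pi_0(f)$ has a closed extension $\pi(f)$ affiliated with $M$, and
$$\Delta(\pi(f))\supset\Delta(1)\sum\pi_0(f_{(1)})\otimes\pi_0(f_{(2)}).$$
4. $\varphi=\operatorname{tr}(\nabla\,\cdot\,)$ for a trace $\operatorname{tr}$, where on each $\ell_xr_y\mathcal F$ the operator $\nabla^2$ is a positive multiple of the closure of $\pi_0(u_0)^*\pi_0(u_0)$.

Thus $(M,\Delta)$ is a measured quantum groupoid with base $\mathbb C^X$ [Le]. Proposition 4.3 determines $X$. For $SU(m,n)$ it has $\binom{m+n}{m}$ points.

**Theorem B.** The set $X$ is a single point for
$$PGL(n,\mathbb R),\quad SL(2n+1,\mathbb R),\quad SL(n,\mathbb H),\quad SO(2n,1),\quad Spin(2n+1,1)\ (n\ge2),\quad E_{6(-26)}.$$
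For these groups $(M,\Delta)$ is a unimodular locally compact quantum group in the sense of [KV].

The starting point is De Commer's method. There are three new ingredients:

* a reduction by a torus, which removes the diffuse centre that obstructs the method when $\tau\ne1$;
* a direct construction of the Haar weight in this setting;
* the identification with the coordinate algebra, through an operator Iwasawa decomposition that needs no special functions.

Sections 3 and 4 largely reprove results of [DM, DC3], in the form needed here.

The result has limits. For $\tau\neq1$ we quantize the twisted algebra $\mathcal O^\chi$. For groups such as $SU(m,n)$ we obtain only a groupoid. We do not claim that the $\pi(f)$ generate $M$; an extra generator is already needed in [KK].

## 2. Conventions and quoted results

We use the conventions of [DM, §1]. The operator $K_\nu$ acts on weight $\mu$ by $q^{(\nu,\mu)}$, and $q_i=q^{(\alpha_i,\alpha_i)/2}$. We have $S^2=\operatorname{Ad}K_{-2\rho}$ and
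$$R=\sum\mathsf r\otimes\mathsf s=\Big(1+\sum_i(q_i^{-1}-q_i)E_i\otimes F_i+\cdots\Big)q^{-(\mathrm{wt},\mathrm{wt})}.$$
Further,
$$(\Delta\otimes\iota)R=R_{13}R_{23},\qquad(\iota\otimes\Delta)R=R_{13}R_{12},\qquad Ru_1u_2=u_2u_1R.$$
Put $R^\tau=(\tau\otimes\iota)R=(\iota\otimes\tau)R$. We write $\xi_\mu$ for a unit highest weight vector of $V_\mu$, and $q^\bullet$ for an unspecified real power of $q$.

The algebra $\mathcal O$ carries its untwisted product and the compact involution, so $u$ is unitary. Its Haar state is $h$ and its von Neumann algebra is $A$. We let $U_q(\mathfrak g)$ act by $z\triangleright u=uz$, and weights in $\mathcal O$ refer to this action.

**(F1) Borel quotients** [Jo, 9.2.12; DM, §1.2]. Let $\mathcal O^\pm$ be the restrictions of $\mathcal O$ to $U_q(\mathfrak b^\pm)$. The images $T^\pm$ of $u$ are triangular. Their diagonal parts $t^\pm$ act on weight $\mu$ by elements $t^\pm_\mu$. Write
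$$T^+=t^+N^+,\qquad (T^-)^{-1}=N^-(t^-)^{-1}.$$
On $V_{\varpi_i}$, use indices $1,2$ for the unit vectors $\xi_{\varpi_i}$ and $q_i^{1/2}F_i\xi_{\varpi_i}$. Put $n_i^+=N^+_{12}$ and $n_i^-=N^-_{21}$. For either lattice, $\mathcal O^\pm$ is generated by the $n_i^\pm$ and the $t^\pm_\mu$ with $\mu\in\Lambda$.

**(F2) The Haar state** [LS, RY]. The operator $\nabla_0=|u_0|\in A$ is injective and has countable spectrum. It implements the modular group of $h$, which is $u\mapsto K_{-2\rho}^{it}uK_{-2\rho}^{it}$.

**(F3) Ideals** [Jo, HLT]. The algebra $\mathcal O$ is Noetherian and is graded by $\Lambda\times\Lambda$ through row and column weights. Each nonzero homogeneous prime contains $u_0^*u_0$. Hence each nonzero homogeneous ideal contains a power of $u_0^*u_0$.

**(F4) The K-matrix** [BK; DM, §4 and Appendix A]. For simply connected $G$, put $c=(\epsilon\tau(\epsilon))^{-1}$. There is an invertible matrix $\mathsf k$ over $\mathbb C$ with
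$$\mathsf k^{V\otimes V'}=R^{-1}\mathsf k_1R^\tau\mathsf k_2,\qquad\tau(\mathsf k)^*=c\,\mathsf k .$$
It is the $*$-compatible K-matrix of the standard quantum symmetric pair for $G_{\mathbb R}$, rescaled by a phase on each irreducible module. Up to an antipode, it is a product of the quasi-K-matrix, a diagonal operator and Lusztig's braid operators. We use two consequences of this formula.

* **(a)** It is continuous in $q\in(0,1]$, and at $q=1$ it equals $\tau(v)^{-1}\epsilon v$ for some $v\in U$. Indeed, the quasi-K-matrix is integral [BW] and specializes to $1$. The other factors specialize to the element implementing the Cartan involution.
* **(b)** It maps weight $\mu$ into the weights $\tau\Theta\mu+(1-\Theta)Q$, where $\Theta$ is the involution of the Satake diagram on weights. Indeed, the equations that uniquely determine the quasi-K-matrix are homogeneous modulo $(1-\Theta)Q$.

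For adjoint $G$, we lift $\epsilon$ and restrict $\mathsf k$.

## 3. The compact quantum symmetric space

Put $Z=\tau(u)^*\mathsf k u$. By (F4) and $Ru_1u_2=u_2u_1R$,
$$Z^{V\otimes V'}=R^{-1}Z_1R^\tau Z_2,\qquad\tau(Z)^*=cZ,\qquad\Delta(Z)=\tau(u)^*Zu.\tag{3.1}$$
In the last formula, the entries of $Z$ lie in the first tensor factor and those of $u$ in the second.

The partial transpose of $R^\tau$ is triangular and invertible, so the first formula determines all products of entries of $Z$. These entries therefore span a coideal $*$-subalgebra $\mathcal B\subset\mathcal O$. Let $B\subset A$ be its weak closure.

We have $z\triangleright Z=\tau S(z_{(1)})Zz_{(2)}$, so $Z(\xi,\eta)$ has weight $\mathrm{wt}\,\eta-\tau\,\mathrm{wt}\,\xi$. Naturality with respect to the braiding gives
$$Z_1R^\tau Z_2R^{-1}=R_{21}^{-1}Z_2R^\tau_{21}Z_1.\tag{3.2}$$

**Lemma 3.1.** The modular group of $h|_B$ is $K_{-2\rho}^{it}\triangleright$.

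*Proof.* Equation (3.2) says that for $b\in\mathcal B$,
$$\sum Z\mathsf r\,(S^{-1}\mathsf s\triangleright b)=\sum(\tau\mathsf r\triangleright b)\,\mathsf sZ.$$
Apply $h$, and move the action onto $Z$ using $h((z\triangleright b)b')=h(b(Sz\triangleright b'))$. Drinfeld's element $\mathbf u$ satisfies $\mathbf u^{-1}=\sum S^{-2}(\mathsf s)\mathsf r=\sum\mathsf sS^2(\mathsf r)$. We obtain
$$\sum\mathsf s\,[h(Zb)\mathbf u^{-1}]\,\tau S(\mathsf r)=\sum\mathsf s\,[\mathbf u^{-1}h(bZ)]\,\tau S(\mathsf r).$$
The map $m\mapsto\sum\mathsf s\,m\,\tau S(\mathsf r)$ is injective by triangularity. Also $\mathbf u$ is $K_{-2\rho}$ times a central element. Hence $h(Zb)=h(b\,(K_{-2\rho}\triangleright Z))$, which is the KMS condition. ∎

**Lemma 3.2.** The elements $a_\mu=Z(\xi_\mu,\xi_\mu)$, for dominant $\mu$, are commuting, normal and injective. They satisfy $a_{\tau\mu}^*=c(\mu)a_\mu$ and
$$a_\mu b=q^{-(\mu+\tau\mu,\mathrm{wt}\,b)}ba_\mu\qquad(b\in\mathcal B\text{ a weight vector}).\tag{3.3}$$

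*Proof.* Multiply (3.2) on the left by $R_{21}$ and take the $(\xi_\mu,\eta)$ entry in the first leg, where $\eta$ has weight $\lambda$. This gives
$$Z(\xi_\mu,\eta)\,K_{-\mu-\tau\lambda}ZK_\lambda\equiv ZK_{-\tau\mu}\,Z(\xi_\mu,\eta),$$
modulo the right ideal generated by the $Z(\xi_\mu,\eta')$ with $\mathrm{wt}\,\eta'>\lambda$. For $\eta=\xi_\mu$ this is (3.3). Together with (3.1), it proves everything except injectivity.

The kernel projection $z$ of $a_\mu$ is central in $B$ and $\mathbb T$-invariant. Suppose $z\neq0$. Since $Z$ is invertible, we can choose $b=zZ(\xi_\mu,\eta)\ne0$ with $\lambda=\mathrm{wt}\,\eta$ maximal. The congruence gives $bb^*=q^\bullet b^*b$, and taking norms shows that $b$ is normal.

Lemma 3.1 gives $h(bb^*)=q^{2(\rho,\mu-\lambda)}h(b^*b)$. So $\lambda=\mu$, and $b$ is a multiple of $za_\mu=0$. This is a contradiction. ∎

### Gauss decomposition

Let $\mathcal D$ be generated by $\mathcal O^+$ and $\mathcal O^-$ subject to
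$$RT_1^+T_2^-=T_2^-T_1^+R^\tau.\tag{3.4}$$
This is the double for two skew pairings [DM, §2]. Multiplication $\mathcal O^\mp\otimes\mathcal O^\pm\to\mathcal D$ is bijective.

By (3.4), the matrix $\mathbf Z=(T^-)^{-1}T^+$ satisfies the first relation in (3.1), and
$$\mathbf Z_2T_1^+=T_1^+R^\tau\mathbf Z_2R^{-1},\qquad t_\mu^+\mathbf Z(t_\mu^+)^{-1}=K_{\tau\mu}\mathbf ZK_{-\mu}.\tag{3.5}$$
The linear map $\mathcal O\to\mathcal D$, $u\mapsto\mathbf Z$, is injective because $U_q(\mathfrak b^-)U_q(\mathfrak b^+)=U_q(\mathfrak g)$. Its image $\mathcal Z$ is therefore a subalgebra which maps onto $\mathcal B$ by $\mathbf Z\mapsto Z$.

For all $\mu\in\Lambda$ put $a_\mu=(t_\mu^-)^{-1}t_\mu^+$. This agrees with the earlier notation, and $\mathbf Z=N^-aN^+$, where $a$ acts on weight $\mu$ by $a_\mu$. Equation (3.4) gives $t_\mu^+t_\nu^-=q^{(\mu-\tau\mu,\nu)}t_\nu^-t_\mu^+$. Hence
$$\hat a_\mu=q^{-\kappa(\mu)-2(\rho,\mu)}a_\mu,\qquad\kappa(\mu)=\tfrac12(\mu-\tau\mu,\mu),$$
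is multiplicative in $\mu$.

Grade $\mathcal D$ by the row weights of $T^\pm$. By (F1), the degree zero part $\mathcal D_0$ is spanned by the monomials
$$n^+_{i_1}\cdots n^+_{i_k}\,a_\mu\,n^-_{j_1}\cdots n^-_{j_l}.\tag{3.6}$$
The elements $n_i^+$, $a_\mu$, $n_j^-$ have weights $-\alpha_i$, $\mu-\tau\mu$, $\alpha_{\tau j}$. Both $a_{2\rho}n_i^+$ and $n_i^-a_{2\rho}$ are multiples of entries of $\mathbf Z$ on $V_{2\rho}$. So $\mathcal D_0=\mathcal Z[a_{2\rho}^{-1}]$.

In any normal representation of $B$, the algebra $\mathcal D_0$ thus acts by adjointable operators on the dense space of vectors whose $a_{2\rho}$-spectral support avoids $0$. There, (3.1) and uniqueness of Gauss decomposition give
$$N^-=\tau(N^+)^*,\qquad n_j^-=(n^+_{\tau j})^*.\tag{3.7}$$

The $(1\otimes2,\,2\otimes1)$ entry of (3.4) on $V_{\varpi_i}\otimes V_{\varpi_j}$ is
$$T^-_{21}T^+_{12}=q^\bullet T^+_{12}T^-_{21}+(q_i^{-1}-q_i)\big(\delta_{ij}\,t^-_{\varpi_j}t^+_{\varpi_i-\alpha_i}-\delta_{i,\tau j}\,t^-_{\varpi_j-\alpha_j}t^+_{\varpi_i}\big).$$
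Since $n_i^+=q_i^{-1}T^+_{12}(t^+_{\varpi_i})^{-1}$ and $n_j^-=-(t^-_{\varpi_j-\alpha_j})^{-1}T^-_{21}$, this becomes
$$n_j^-n_i^+=q^\bullet n_i^+n_j^-+(q_i^{-2}-1)(\delta_{i,\tau j}-\delta_{ij}a_{-\alpha_i}).\tag{3.8}$$

### The structure of $B$

On a $\Lambda$-graded Hilbert space, let $k_\nu$ act on weight $\mu$ by $q^{(\nu,\mu)}$. Call $p\mu\in L$ the *degree* of weight $\mu$, and let $r_\gamma$ project onto degree $\gamma$.

**Proposition 3.3.** There are a finite set $X\subset\operatorname{Hom}(\Lambda^\tau,\mathbb C^\times)$ and a faithful normal $\Lambda$-graded representation $\mathcal H=\bigoplus_{x\in X}\mathcal H_x$ of $B$ with the following properties.

1. The weight spaces are finite-dimensional. Their algebraic sum is $\mathcal V=\bigoplus_x\mathcal B\Omega_x$, where $\Omega_x\in\mathcal H_x$ has weight zero and is killed by all $n_i^-$.
2. There is a group of central unitaries $w_\gamma\in B$ of weight $\gamma\in L$. It gives identifications
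$$\mathcal H=\ell^2(L)\otimes r_0\mathcal H,\qquad B=W^*(L)\bar\otimes\bigoplus_x\mathbb B(r_0\mathcal H_x).$$
3. Each $x$ extends to $\Lambda$ so that $\overline{x(\tau\mu)}=c(\mu)x(\mu)$ and $\hat a_\mu=x(\mu)w_{\mu-\tau\mu}k_{-\mu-\tau\mu}$ on $\mathcal H_x$.
4. $h(b)=\operatorname{Tr}(d\,r_\gamma br_\gamma)$ for each $\gamma\in L$, where $d$ is a positive multiple of $k_{-2\rho}$ on each $\mathcal H_x$.

*Proof.* Let $e\in B$ project onto the joint kernel of the $a_{2\rho}n_i^-$. It is $\mathbb T$-invariant and commutes with the $a_\mu$. Each $n_i^-$ dilates the spectrum of $|a_{2\rho}|$ by a factor greater than $1$. So in any nonzero normal representation, vectors near the top of that spectrum lie in the range of $e$. Thus $e$ has central support $1$.

By (3.6) and (3.7), $eBe$ is the abelian algebra generated by the $\hat a_\mu e$. Their joint spectral measure lives on the characters $x$ of $\Lambda$ with $\overline{x\circ\tau}=cx$.

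For dominant $\lambda\in\Lambda^\tau$, let $\tau_\lambda$ be the involution of $V_\lambda$ that implements $\tau$ and fixes $\xi_\lambda$. Put
$$\mathrm{ch}_\lambda(x)=\sum_{\mu\in\Lambda^\tau}\operatorname{Tr}\big(\tau_\lambda|V_\lambda(\mu)\big)\,x(\mu).$$
The coefficients are integers depending continuously on $q$, so these are the classical twining characters. They are invariant under the $\tau$-fixed Weyl group $W^\tau$ and have leading term $x(\lambda)$. Hence they span the $W^\tau$-invariants.

The quantum trace is invariant under conjugation by $u$, and $Z^{-1}\tau_\lambda=u^{-1}\mathsf k^{-1}\tau_\lambda u$. On the other hand, $Z^{-1}=(N^+)^{-1}a^{-1}(N^-)^{-1}$ gives $eZ^{-1}e=a^{-1}e$. Therefore, almost everywhere,
$$\mathrm{ch}_\lambda(x^{-1})=\operatorname{Tr}(K_{2\rho}\mathsf k^{-1}\tau_\lambda).\tag{3.9}$$
So $x|_{\Lambda^\tau}$ lies in a single $W^\tau$-orbit. Let $X$ be the set of restrictions that have positive measure, with spectral projections $e_x$.

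Two admissible extensions of one $x\in X$ differ by a unitary character of $\Lambda/\Lambda^\tau\cong L$. The torus $\mathbb T$ permutes these extensions transitively and preserves $h$. Choose one extension for each $x$. We obtain $Z(B)\cong eBe\cong\bigoplus_XW^*(L)$, with the $w_\gamma$ defined by $\hat a_\mu e_x=x(\mu)w_{\mu-\tau\mu}e_x$.

Let $(\mathcal H_x,\Omega_x)$ be the GNS representation of $h(e_x\cdot e_x)$. It is graded, and its commutant is generated by the $w_\gamma$. These shift the degree, which proves (2). Statement (3) follows from (3.3).

Torus invariance of $h$ gives the formula in (4) with some injective trace class density on $r_0\mathcal H$. Lemma 3.1 identifies this density. In particular the weight spaces are finite-dimensional, and (1) follows because $\mathcal B\Omega_x$ is graded and dense in $\mathcal H_x$. ∎

Put $\epsilon_x=x/|x|\in\mathbb T$. Write $1_x$ for the projection onto $\mathcal H_x$, and $\boldsymbol\epsilon=\sum\epsilon_x1_x$.

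**Proposition 3.4.** There is an upper triangular matrix $T$ of adjointable operators on $\mathcal V$, commuting with the $1_x$ and with invertible diagonal, such that $T(\xi,\eta)$ has degree $p(\mathrm{wt}\,\eta)$ and
$$T_1T_2=\chi\,T^{V\otimes V'},\qquad Z=\tau(T)^*\boldsymbol\epsilon\,T,\qquad Z_2T_1=T_1R^\tau Z_2R^{-1}.\tag{3.10}$$
Conjugation by $w_\gamma$ sends $T$ to $K_\gamma T$. Conjugation by the unitary of $\mathcal H$ representing $s\in\mathbb T^\tau$ sends $T$ to $s^{-1}Ts$.

*Proof.* On $\mathcal H_x$ define
$$t_\mu=q^{(\rho,\mu)}|x(\mu)|^{1/2}\,k_{-\mu/2}\,w_{p\mu}\,k_{-\mu/2}.$$
Using $k_\nu w_\gamma=q^{(\nu,\gamma)}w_\gamma k_\nu$ and $p\mu-p\tau\mu=\mu-\tau\mu$, we find
$$t_\mu t_\nu=\chi(\mu,\nu)t_{\mu+\nu},\qquad t_{\tau\mu}^*\,\epsilon_x(\mu)\,t_\mu=a_\mu.$$

By (3.5), $t_\mu$ conjugates $\mathcal D_0$ exactly as $t_\mu^+$ does. So the map $t_\mu^+b\mapsto t_\mu b$ on $\mathcal D=\bigoplus t_\mu^+\mathcal D_0$ is multiplicative up to the factor $\chi$. Let $T=tN^+$ be the image of $T^+$. Then (3.10) follows from (3.5) and (3.7).

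The remaining statements follow from the formula for $t_\mu$, since $N^+(\xi,\eta)$ has weight $\mathrm{wt}\,\eta-\mathrm{wt}\,\xi$. ∎

## 4. The base, and the proof of Theorem B

The projection $e$ is the same for both lattices. So the set $X$ for $Q$ consists of the restrictions to $Q^\tau$ of the set $X$ for $P$. We now take $\Lambda=P$.

**Lemma 4.1.** On $P^\tau$, each $\epsilon_x$ is $W^\tau$-conjugate to $\epsilon$. Consequently $\epsilon_x=\tau(v)^{-1}\epsilon v$ for some $v\in U$.

*Proof.* By (3.9) and (F4a), the orbit $W^\tau x$ depends continuously on $q$ and tends to $W^\tau\epsilon$ as $q\to1$. On $P^\tau$ we have $\epsilon_x^2=c^{-1}$, which has finitely many solutions. So the orbit of the phase is constant.

For the last statement, $W^\tau$ has representatives in $U^\tau$, and elements of $\mathbb T$ that agree on $P^\tau$ differ by some $\tau(s)^{-1}s$. ∎

Let $\beta_i$ be the sum of the roots in the set $\{\alpha_i,\alpha_{\tau i}\}$. The $\beta_i$ are the simple roots of a reduced root system $\Sigma$ with Weyl group $W^\tau$ and simple reflections $s_i$. Each $x\in X$ is real on $\Sigma$.

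**Lemma 4.2.** For $x\in X$ and each $i$, either $x(\beta_i)>1$, or else $x(\beta_i)<0$ and $s_ix\in X$.

*Proof.* We have $a_{-\alpha_i}=q^{\kappa(\alpha_i)-(\alpha_i,\alpha_i)}\hat a_{-\alpha_i}$, and this scalar factor exceeds $1$. By (3.7) and (3.8),
$$(n_j^+)^*n_i^+e=(q_i^{-2}-1)(\delta_{ij}-\delta_{i,\tau j}a_{-\alpha_i})e.$$
This Gram matrix is positive. If $i\ne\tau i$, we get $|a_{-\alpha_i}|e\le e$, so $x(\beta_i)=|x(\alpha_i)|^2>1$. If $i=\tau i$, we get $x(\alpha_i)>1$ or $x(\alpha_i)<0$.

Suppose that $i=\tau i$, $x(\alpha_i)<0$ and $s_ix\notin X$. Let $I\subset\mathcal B$ be the $*$-algebra of weight zero elements killed by $E_i$ and $F_i$. The last relation of (3.10) reads
$$T^{-1}bT=\sum\mathsf r\otimes(S^{-1}\mathsf s\triangleright b).\tag{4.1}$$
Its top $2\times2$ block on $V_{\varpi_i}$ shows that $I$ commutes with $n_i^+$, and hence with $n_i^-$.

Let $z$ be the same block of $Z$. The algebra $I$ contains the $a_\mu$ with $\mu\in P^\tau$ dominant and orthogonal to $\alpha_i$. It also contains
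$$C=q_i^2z_{11}+z_{22},\qquad b_0=\sum_{j\ne i}\big((Z^*Z)(\xi_{\varpi_j},\xi_{\varpi_j})-a_{\varpi_j}^*a_{\varpi_j}\big).$$
Let $f$ project onto the joint eigenspace of all these elements that contains $\Omega_x$.

The kernel of $b_0$ contains the $w_\gamma\Omega_y$, is stable under $n_i^\pm$, and is killed by $n_j^-$ for $j\ne i$. A suitable power of $n_i^-$ therefore sends any weight vector in it to a nonzero vector of $e\mathcal H$. Comparing weights, this kernel is spanned by the $w_\gamma(n_i^+)^k\Omega_y$.

Since $z_{22}=n_i^-a_{\varpi_i}n_i^++a_{\varpi_i-\alpha_i}$, equation (3.8) gives
$$C\Omega_y=(1+y(\alpha_i)^{-1})a_{\varpi_i}\Omega_y=q^{2(\rho,\varpi_i)}\big(y(\varpi_i)+y(s_i\varpi_i)\big)\Omega_y.$$
Thus $f1_y\ne0$ forces $y\in\{x,s_ix\}$, and so $f\le1_x$.

Let $\mathsf a$ be the eigenvalue of $z_{11}$ on $\Omega_x$, and let $N\le\infty$ be the number of nonzero vectors $(n_i^+)^k\Omega_x$. Proposition 3.3(4) gives
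$$\frac{h(fz_{11})}{h(f)}=\mathsf a\,\frac{\sum_{k<N}q_i^{4k}}{\sum_{k<N}q_i^{2k}}=\mathsf a\,\frac{1+q_i^{2N}}{1+q_i^2}.$$
But $f$ lies in the weak closure of $I$, so invariance of $h$ makes $h(fz)$ a scalar matrix. Hence $h(fC)=(1+q_i^2)h(fz_{11})$. This gives $x(\alpha_i)^{-1}=q_i^{2N}\ge0$, a contradiction. ∎

**Proposition 4.3.** For any $x\in X$,
$$X=\{y\in W^\tau x:\ y(\beta)\notin(0,1]\text{ for all }\beta\in\Sigma^+\}.$$

*Proof.* Suppose $y\in X$ and $y(\beta)\in(0,1]$, with $\beta$ of minimal height among all such pairs. By Lemma 4.2, $\beta$ is not simple. Choose $i$ with $(\beta,\beta_i)>0$. If $y(\beta_i)>1$, the pair $(y,s_i\beta)$ contradicts minimality. Otherwise $(s_iy,s_i\beta)$ does.

Conversely, let $y=wx$ satisfy the condition, with $w\neq1$. Choose $i$ with $w\beta_i<0$. Since $y(-w\beta_i)=x(\beta_i)^{-1}$, we must have $x(\beta_i)<0$. So $s_ix\in X$ and $y=(ws_i)(s_ix)$. Now use induction on the length of $w$. ∎

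*Proof of Theorem B.* The real forms $\mathfrak{sl}(2n+1,\mathbb R)$, $\mathfrak{sl}(n,\mathbb H)$, $\mathfrak{so}(2n+1,1)$ and $\mathfrak e_{6(-26)}$ have $\epsilon=1$. Then every $x\in X$ is positive on $P^\tau$ and strictly dominant. There is only one such point in a $W^\tau$-orbit.

For $\mathfrak{sl}(2n,\mathbb R)$ and $\mathfrak{so}(2n,1)$, the system $\Sigma$ has type $B_n$. The sign $\epsilon$ is $-1$ on the short roots $\pm e_k$ and $+1$ on the long roots. Since $\varpi_n$ is minuscule, $\mathrm{ch}_{\varpi_n}$ is the spin character of $B_n$.

By (F4b), the right side of (3.9) vanishes unless some weight $\mu$ of $V_\lambda$ has $(1-\Theta)\mu\in(1-\Theta)Q$. Here $\Theta=-1$ in the first case, and $\Theta$ is the reflection in $e_1$ in the second. No weight of $V_{\varpi_n}$ meets this condition. So the spin character vanishes, which means that $x(e_k)=-1$ for some $k$.

Proposition 4.3 gives $x(e_k\pm e_l)>1$ for $k<l$. Hence
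$$x(e_1)<\dots<x(e_n)=-1.$$
These numbers are determined by the orbit of $x$, and the $e_k$ span $Q^\tau$. So $X$ is a point for the adjoint groups $PGL(2n,\mathbb R)$ and $SO(2n,1)$.

When $X$ is a point, $\Delta$ is unital and Theorem A(1) gives the axioms of [KV]. ∎

## 5. The quantum groupoid and its Haar weight

### Construction

Grade $\mathcal O$ by $L\times L$, applying $p$ to row and column weights. This defines an action of the torus $\hat L\times\hat L$ on $A$. Let $\tilde A$ be the crossed product. Its normal modules $\mathcal K$ are the normal $A$-modules with a compatible bigrading. Write $\ell_\gamma$ and $r_\gamma$ for the grading projections. Define
$$\mathcal K\boxtimes\mathcal K'=\bigoplus_\gamma r_\gamma\mathcal K\otimes\ell_\gamma\mathcal K',\qquad\mathcal H\boxtimes\mathcal K=\bigoplus_\gamma r_\gamma\mathcal H\otimes\ell_\gamma\mathcal K.$$
Through $\Delta$, the first is an $\tilde A$-module and the second is a normal $L$-graded $B$-module.

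By Proposition 3.3(2), every normal $L$-graded $B$-module is a sum of copies of the $\mathcal H_y$, which are irreducible and inequivalent as graded modules. We therefore have a multiplicity space and a unitary, both natural in $\mathcal K$:
$$\mathcal F(\mathcal K)=\Delta(e)(\mathcal H\boxtimes r_0\mathcal K),\qquad\Gamma:\mathcal H\boxtimes\mathcal K\to\bigoplus_yr_y\mathcal F(\mathcal K)\otimes\mathcal H_y.$$
Here $r_y=\Delta(1_y)$, and we put $\ell_x=1_x\otimes1$. The unitary $\Gamma$ preserves degrees and satisfies $\Gamma\Delta(b)=(1\otimes b)\Gamma$. We extend it by zero to $\mathcal H\otimes\mathcal K$.

We have $(1_x\otimes1)\Delta(1_y)\ne0$, as one sees by applying $\iota\otimes h$. Also $\mathcal H\otimes\mathcal K$ is a sum of spaces $\mathcal H\boxtimes\mathcal K'$, where $\mathcal K'$ is $\mathcal K$ with shifted left grading. Hence $\ell_xr_y\neq0$.

Uniqueness of multiplicity spaces gives an associative identification
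$$\mathcal F(\mathcal K\boxtimes\mathcal K')=\bigoplus_yr_y\mathcal F(\mathcal K)\otimes\ell_y\mathcal F(\mathcal K'),\qquad\Gamma_{\mathcal K\boxtimes\mathcal K'}=(1\otimes\Gamma_{\mathcal K'})(\Gamma_{\mathcal K}\otimes1).$$

**Define $M$ to be the algebra of bounded natural endomorphisms of the functor $\mathcal F$.** Concretely, for a faithful module $\mathcal K_0$, it is the commutant of $\tilde A'$ on the Hilbert space $\mathcal F(\mathcal K_0)$. Define $\Delta(m)$ as the value of $m$ on $\mathcal K\boxtimes\mathcal K'$, extended by zero. This is natural in both variables, so it lies in $M\bar\otimes M$. The map $\Delta$ is normal and coassociative, and has the stated values on $\ell_xr_z$.

The same definitions apply to the functor $\mathcal K\mapsto\mathcal K\oplus\mathcal F(\mathcal K)$. They give a linking von Neumann algebra with coproduct, whose diagonal corners are $\tilde A$ and $M$. The corner $\tilde A$ has central support $1$.

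Choose an orthonormal basis of weight vectors $v_i\in\mathcal H_{x(i)}$. Write $|i|$ for the degree of $v_i$, and $dv_i=d_iv_i$. The operators
$$\Gamma_{ij}=(1\otimes v_j^*)\Gamma(v_i\otimes1):\mathcal K\to\mathcal F(\mathcal K)$$
lie in the linking algebra and satisfy $\Gamma_{ij}=\ell_{x(i)}r_{x(j)}\Gamma_{ij}\ell_{|i|}r_{|j|}$. By construction,
$$\Delta(\Gamma_{ij})=\sum_k\Gamma_{ik}\otimes\Gamma_{kj},\qquad\sum_i\Gamma_{ij}\Gamma_{ij'}^*=\delta_{jj'}r_{x(j)}.\tag{5.1}$$

**Lemma 5.1.** The matrix $\big((d_i/d_j)^{1/2}\Gamma_{ij}\big)$ is a unitary from $\bigoplus_jr_{|j|}\mathcal K$ onto $\bigoplus_i\ell_{x(i)}\mathcal F(\mathcal K)$.

*Proof.* If $x(j)=x(j')$, write $|v_j\rangle\langle v_{j'}|=b\,r_{|j'|}$ with $b\in B$. Then $h(b)=\delta_{jj'}d_j$ and
$$\Gamma_{ij}^*\Gamma_{ij'}=\ell_{|i|}\,(\omega_{v_i}\otimes\iota)(\Delta b)\,\ell_{|i|}r_{|j'|}.$$
Sum with weights $d_i$, first over one degree and then over all degrees. Proposition 3.3(4) and invariance of $h$ give
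$$\sum_id_i\Gamma_{ij}^*\Gamma_{ij'}=\delta_{jj'}d_jr_{|j|}.$$
If $x(j)\ne x(j')$, every term vanishes. So the matrix is an isometry.

Let $(\zeta_i)$ be orthogonal to its range. Multiplying by $\ell_\gamma$, we get $\sum_{|i|=\gamma}d_i^{1/2}\Gamma_{ij}^*\zeta_i=0$ for all $j$ and $\gamma$. Fix $\gamma$. The vector $\Omega=(d_i^{1/2}v_i)_i$ is cyclic for $B$ in $\mathcal L=\bigoplus_{|i|=\gamma}\mathcal H_{x(i)}$. Since $\Delta(\mathcal B)(1\otimes\mathcal O)=\mathcal B\otimes\mathcal O$, the vectors $\Delta(b)(\Omega\otimes\eta)$ are total in $\mathcal L\otimes\mathcal K$.

For $w\in\mathcal H$, put $\Xi=(\Gamma^*(\zeta_i\otimes w))_i\in\mathcal L\otimes\mathcal K$. Then
$$\langle\Xi,\Delta(b)(\Omega\otimes\eta)\rangle=\sum_{|i|=\gamma}d_i^{1/2}\langle\zeta_i\otimes b^*w,\Gamma(v_i\otimes\eta)\rangle.$$
The right side is continuous in $b^*w$ and vanishes when $b^*w$ is replaced by any $v_j$. So $\Xi=0$ for all $w$, and all $\zeta_i$ vanish. ∎

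### The weight

Let $h_{\gamma\gamma'}$ be the normal state of $\tilde A$ that extends $h$ and is supported under $\ell_\gamma r_{\gamma'}$. The dual weight is $\tilde h=\sum h_{\gamma\gamma'}$. Checking on elements $a\ell_\alpha r_\beta$ with $a\in A$ gives
$$(\iota\otimes h_{\gamma'\gamma''})\Delta(z)=\sum_\gamma h_{\gamma\gamma''}(z)\,\ell_\gamma r_{\gamma'}\qquad(z\in\tilde A),\tag{5.2}$$
as well as the mirror image of this formula.

By (F2), $\nabla_0$ implements the modular group of $\tilde h$. So $\tilde h=\operatorname{tr}(\nabla_0\,\cdot\,)$ for a normal semifinite faithful trace. This trace extends uniquely to the linking algebra.

By (F2), conjugation by $d^{-it}\otimes\nabla_0^{it}$ sends $\Delta(b)$ to $\Delta(d^{it}bd^{-it})$. It also preserves degrees. Hence
$$\Gamma(d^{-it}\otimes\nabla_0^{it})=(\nabla^{it}\otimes d^{it})\Gamma$$
for a positive injective operator $\nabla$ affiliated with $M$ and commuting with the $\ell_x$ and $r_y$. In entries,
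$$\Gamma_{ij}\nabla_0=d_id_j\,\nabla\,\Gamma_{ij}.\tag{5.3}$$

Put $\varphi=\operatorname{tr}(\nabla\,\cdot\,)$ on $M$. This weight is normal, semifinite and faithful. For any $j$ with $x(j)=y$, equations (5.1) and (5.3) give $\nabla r_y=\sum_i(d_id_j)^{-1}\Gamma_{ij}\nabla_0\Gamma_{ij}^*$. Therefore
$$\varphi(r_ymr_y)=\sum_i(d_id_j)^{-1}\,\tilde h(\Gamma_{ij}^*m\Gamma_{ij})\qquad(m\ge0).\tag{5.4}$$

*Proof of Theorem A(1).* Let $m\ge0$ with $\varphi(m)<\infty$. Fix $j$ and put $y=x(j)$. The scalar matrix
$$\mathsf m_{ii'}=h_{|i||j|}(\Gamma_{ij}^*m\Gamma_{i'j})$$
is block diagonal with respect to degree, bounded and positive. By (5.4), $\sum_i\mathsf m_{ii}/d_i<\infty$.

By (5.1), $r_{x(k)}\otimes\Gamma_{kj}=\sum_i\Delta(\Gamma_{ij})(\Gamma_{ik}^*\otimes1)$. Hence
$$(1\otimes\Gamma_{kj}^*)\Delta(m)(1\otimes\Gamma_{kj})=\sum_{i,i'}(\Gamma_{ik}\otimes1)\,\Delta(\Gamma_{ij}^*m\Gamma_{i'j})\,(\Gamma_{i'k}^*\otimes1).$$
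The right side is a product of a bounded row, matrix and column. Apply $\omega_\zeta\otimes h_{|k||j|}$ and use (5.2). Then (5.4) gives
$$\varphi\big(r_y\,(\omega_\zeta\otimes\iota)(\Delta m)\,r_y\big)=d_j^{-1}\sum_kd_k^{-1}\sum_{i,i'}\mathsf m_{ii'}\langle\Gamma_{ik}^*\zeta,\Gamma_{i'k}^*\zeta\rangle.\tag{5.5}$$

Write $\mathsf m$ as a sum of positive rank one matrices $(z_i\bar z_{i'})$. Each has $\sum|z_i|^2/d_i<\infty$. Apply the adjoint of the unitary in Lemma 5.1 to the vector $(d_i^{-1/2}\bar z_i\,\ell_{x(i)}\zeta)_i$. This gives
$$\sum_kd_k^{-1}\Big\|\sum_i\bar z_i\Gamma_{ik}^*\zeta\Big\|^2=\sum_id_i^{-1}|z_i|^2\,\|\ell_{x(i)}\zeta\|^2.$$
So (5.5) equals
$$\sum_i(d_id_j)^{-1}\mathsf m_{ii}\|\ell_{x(i)}\zeta\|^2=\sum_x\varphi(\ell_xr_ym\ell_xr_y)\|\ell_x\zeta\|^2.$$
Summing over $y$ proves left invariance.

Now replace $\Gamma_{ij}$ by $(d_j/d_i)^{1/2}\Gamma_{ji}$, exchange $\ell$ and $r$, and flip $\Delta$. This exchanges the unitarity of $\Gamma$ with Lemma 5.1, and preserves (5.1)–(5.3). The same proof therefore gives right invariance of the same weight.

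The kernel of $\Delta$ is a weakly closed ideal. By invariance it contains no nonzero positive element of finite weight, so it is zero.

Finally, take $m=1$ in (5.4), multiply by $d_j$ and sum over $|j|=0$. Since $\sum_j\Gamma_{ij}^*\Gamma_{ij}=\ell_{|i|}$, we get $\varphi(1)\ge\sum_id_i^{-1}\ge\dim\mathcal H$. Suppose $G_{\mathbb R}$ is noncompact. Then either $L\neq0$, or $\tau=1$ and some $x(\alpha_i)<0$. In the second case $n_i^+$ is injective on $1_x\mathcal V$ by (3.8). In both cases $\dim\mathcal H=\infty$. ∎

## 6. The coordinate functions

Classically, for $T$ triangular and $u$ unitary, one generically has $Tu=gT'$, with $T'$ triangular and $\tau(g)^*\epsilon_xg=\epsilon_y$ for some $y$. We use this equation to define $g$.

Let $\mathcal W\subset\mathcal H\boxtimes\mathcal K$ be the algebraic sum of the algebraic tensor products $r_\gamma\mathcal V\otimes\ell_\gamma\mathcal K$. By Proposition 3.4, the entries of $Y=Tu$ are adjointable operators on $\mathcal W$. They satisfy
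$$Y_1Y_2=\chi\,Y^{V\otimes V'},\qquad\Delta(Z)=\tau(Y)^*\boldsymbol\epsilon\,Y.\tag{6.1}$$
For $b\in\bigoplus_x\mathbb B(\mathcal H_x)$, put $\beta(b)=\Gamma^*(1\otimes b)\Gamma$.

**Lemma 6.1.** Let $b=|w'\rangle\langle w|$ with $w,w'\in1_x\mathcal V$. Then, as sesquilinear forms on $V\otimes\mathcal W$,
$$\beta(b)\,Y=Y\,\beta(T^{-1}bT).\tag{6.2}$$

*Proof.* Let $\tilde{\mathcal B}$ be the algebra generated by $\mathcal B$ and the $r_\gamma$. We first check that for $b\in\tilde{\mathcal B}$ the matrix $T^{-1}bT$ has entries in $\tilde{\mathcal B}$ and (6.2) holds as an operator identity. For $r_\gamma$ this follows from the degrees of the entries of $T$ and $Y$. For $\mathcal B$ it follows from (3.10) and
$$\Delta(Z_2)Y_1=\tau(u)_2^*\,T_1R^\tau Z_2R^{-1}u_2u_1=Y_1R^\tau\Delta(Z_2)R^{-1}.$$

As an identity of forms, (6.2) passes to the norm closure of the algebra of pairs $(b,T^{-1}bT)$. We show that our rank one operator gives a pair in this closure.

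The element $a_{2\rho}$ is self-adjoint, and its spectrum can accumulate only at $0$. By (4.1), $T^{-1}a_{2\rho}T$ is a bounded triangular matrix whose diagonal entries are positive multiples of $a_{2\rho}$. So its spectrum is also real and can accumulate only at $0$.

Fix a finite set $E$ of nonzero reals. By Runge's theorem, there are polynomials $f_n$ that converge uniformly near both spectra to the locally constant function equal to $1$ at $E$ and to $0$ on the rest of the spectra. Then $f_n(a_{2\rho})\to1_E(a_{2\rho})$ in norm, and $f_n(T^{-1}a_{2\rho}T)$ also converges in norm. Evaluating on $V\otimes\mathcal V$ shows that its limit is $T^{-1}1_E(a_{2\rho})T$.

Choose a finite rank projection $\Pi$, the product of some $1_E(a_{2\rho})$ and a finite sum of $r_\gamma$, whose range contains $w$ and $w'$. The algebra $\tilde{\mathcal B}$ is weakly dense in $\bigoplus\mathbb B(\mathcal H_x)$. Hence $b\in\Pi\tilde{\mathcal B}\Pi$, which completes the proof. ∎

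### Definition and relations

For $\Xi\in\mathcal W$ and $w\in\mathcal V$, put $[\Xi,w]=(1\otimes w^*)\Gamma\Xi$. These vectors span the dense subspace $\mathcal F^0(\mathcal K)=\sum_{i,j}\Gamma_{ij}\mathcal K$. For $w,w'$ in the same block,
$$\langle[\Xi',w'],[\Xi,w]\rangle=\langle\Xi',\beta(|w'\rangle\langle w|)\Xi\rangle,$$
and different blocks give orthogonal vectors.

Use an orthonormal weight basis of $V$. By triangularity there is a matrix $\check T$ with $\sum_c\check T_{cb}T_{ac}=\delta_{ab}$ and $\sum_bT_{bc}\check T_{ab}=\delta_{ac}$. Define
$$g_{ab}[\Xi,w]=\sum_c[Y_{ac}\Xi,\check T_{cb}^*w],\qquad g_{ab}^*[\Xi',w']=\sum_c[Y_{ac}^*\Xi',(T^{-1})_{cb}w'].\tag{6.3}$$

Take the $(a,c)$ entry of (6.2) for the operator $|w'\rangle\langle w|\check T_{cb}$, and sum over $c$. The result says that the two expressions in (6.3) are mutually adjoint. In particular, both are well defined on $\mathcal F^0$.

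View $\Gamma\Xi$ as the antilinear map $w\mapsto[\Xi,w]$ from $\mathcal V$ to $\mathcal F^0$. An adjointable operator $b$ of $\mathcal V$ acts on such maps by $(b\psi)(w)=\psi(b^*w)$. Operators of $\mathcal F^0$ act by composition, and the two actions commute. In this notation (6.3) is equivalent to
$$\Gamma Y=gT\,\Gamma,\qquad\Gamma Y^*=T^*g^*\,\Gamma.\tag{6.4}$$
If $m$ is a matrix of operators on $\mathcal F^0$ with $mT\Gamma=0$, then applying $\check T$ shows that $m=0$.

By (3.10), (6.1) and (6.4),
$$g_1g_2\,\chi\,T^{V\otimes V'}\Gamma=\Gamma Y_1Y_2=\chi\,g^{V\otimes V'}T^{V\otimes V'}\Gamma.$$
So $g_1g_2=\chi g^{V\otimes V'}\chi^{-1}$, and $\pi_0:u\mapsto g$ is a representation of $\mathcal O^\chi$. It commutes with the $\ell_x$ and $r_y$. Similarly, $\Gamma\Delta(Z)=Z\Gamma$ becomes
$$\tau(T)^*\tau(g)^*\Big(\sum\epsilon_x\ell_x\Big)gT\Gamma=\tau(T)^*\Big(\sum\epsilon_yr_y\Big)T\Gamma.$$
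Cancelling gives $\tau(g)^*\epsilon_xg=\epsilon_y$ on $\ell_xr_y\mathcal F^0$. This proves Theorem A(2), apart from faithfulness.

### The density of the Haar weight

The corner entry of (6.4) on $V_{2\rho}$ is
$$\Gamma(t_{-2\rho}\otimes u_0)=\pi_0(u_0)\,t_{2\rho}\,\Gamma,$$
and the analogous formula holds for the adjoints. On each block, $t_{\pm2\rho}^*t_{\pm2\rho}$ is a positive multiple of $d^{\pm2}$. Hence, for a constant $C>0$ depending only on $x(i)$ and $x(j)$,
$$\pi_0(u_0)^*\pi_0(u_0)\,\Gamma_{ij}=C(d_id_j)^{-2}\,\Gamma_{ij}\nabla_0^2=C\,\nabla^2\,\Gamma_{ij}.$$
By (F2) and (5.3), $\mathcal F^0$ contains a total set of eigenvectors of $\nabla$. It is therefore a core for $\nabla^2$. This proves Theorem A(4).

### Faithfulness

Let $J$ be the kernel of $\pi_0$ on $\ell_xr_y\mathcal F^0(\mathcal K_0)$. Each $\pi_0(f)\Gamma_{ij}$ is bounded and natural, so $J$ acts as zero on $\ell_xr_y\mathcal F^0(\mathcal K)$ for every $\mathcal K$.

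Shifting the left or right grading of $\mathcal K$ replaces $\Gamma$ by $\Gamma(w_\gamma\otimes1)$ or $(1\otimes w_\gamma)\Gamma$. By Proposition 3.4 and uniqueness in (6.4), it replaces $g$ by $K_\gamma g$ or $gK_\gamma$.

Likewise, let $s\in\mathbb T^\tau$. Replacing $u$ by $su$ or $us$ replaces $\Gamma$ by $\Gamma(s^{-1}\otimes1)$ or $(1\otimes s^{-1})\Gamma$. It therefore replaces $g$ by $sg$ or $gs$.

So $J$ is stable under all these translations. The group $\mathbb T^\tau$ separates the cosets of $L$ in $\Lambda$, and the $K_\gamma$ separate the points of each coset. Hence $J$ is homogeneous for $\Lambda\times\Lambda$, and is thus also an ideal of $\mathcal O$.

If $J\ne0$, then (F3) shows that a power of $\pi_0(u_0)^*\pi_0(u_0)$ vanishes on $\ell_xr_y\mathcal F^0$. This contradicts the injectivity of $\nabla$, and proves Theorem A(2).

### The coproduct

Let $\pi(f)$ be the Hilbert space adjoint of the formal adjoint of $\pi_0(f)$ on $\mathcal F^0$. It is closed, extends $\pi_0(f)$, and is natural in $\mathcal K$. So it is affiliated with $M$, and $\Delta(\pi(f))$ is its value on $\mathcal K\boxtimes\mathcal K'$.

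The algebraic coproduct respects the involutions. It therefore suffices to prove
$$\langle\zeta\otimes\zeta',g_{ab}[\Xi,w]\rangle=\sum_c\langle g_{ac}^*\zeta\otimes g_{cb}^*\zeta',[\Xi,w]\rangle\tag{6.5}$$
for $\zeta=\Gamma_{kl}\eta_1$, $\zeta'\in\mathcal F^0(\mathcal K')$ and $\Xi=v_i\otimes\eta''$, with $\eta_1\in\mathcal K$ and $\eta''\in\ell_{|i|}(\mathcal K\boxtimes\mathcal K')$.

Let $\mathcal K^0$ be the span of the bihomogeneous eigenvectors of $\nabla_0$. It is dense and $\mathcal O$-stable. By (6.3), both sides of (6.5) are continuous in $\eta_1$ and $\eta''$. So we may assume that $\eta_1\in\mathcal K^0$ and that $\eta''=\eta\otimes\eta'$ with $\eta\in\mathcal K^0$. Then $\zeta$ and all $g_{ac}^*\zeta$ are finite sums of eigenvectors of $\nabla$.

Only finitely many basis vectors $v_j$ have a given degree and a given value of $d_j$. By (5.3), the map $\Gamma_\zeta=(\zeta^*\otimes1)\Gamma$ therefore sends the algebraic tensor product $\mathcal V\otimes\mathcal K^0$ into $\mathcal V$. The same holds with $g^*_{ac}\zeta$ in place of $\zeta$. On these vectors, (6.4) reads
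$$\Gamma_\zeta Y_{ad}=\sum_cT_{cd}\,\Gamma_{g_{ac}^*\zeta}.$$

Write $Y'$ and $Y''=Yu$ for the matrices belonging to $\mathcal K'$ and $\mathcal K\boxtimes\mathcal K'$. It follows that
$$\langle\zeta\otimes\zeta',[Y''_{ae}\Xi,w]\rangle=\sum_c\big\langle\zeta',[Y'_{ce}(\Gamma_{g_{ac}^*\zeta}\otimes1)\Xi,w]\big\rangle.$$
Replace $w$ by $\check T_{eb}^*w$ and sum over $e$. By (6.3), the result is (6.5). This proves Theorem A(3) and completes the proof of Theorem A. ∎

## References

* [BK] M. Balagović, S. Kolb, *Universal K-matrix for quantum symmetric pairs*, J. reine angew. Math. 747 (2019); arXiv:1507.06276.
* [BW] H. Bao, W. Wang, *Canonical bases arising from quantum symmetric pairs*, Invent. Math. 213 (2018).
* [DC1] K. De Commer, *On a correspondence between $SU_q(2)$, $\widetilde E_q(2)$ and $\widetilde{SU}_q(1,1)$*, Comm. Math. Phys. 304 (2011); arXiv:1004.4307.
* [DC2] K. De Commer, *Representation theory of quantized enveloping algebras with interpolating real structure*, SIGMA 9 (2013); arXiv:1307.3642.
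* [DC3] K. De Commer, *Invariant quantum measure on $q$-deformed twisted adjoint orbits*, arXiv:2001.11734.
* [DC4] K. De Commer, *Quantisation of semisimple real Lie groups*, arXiv:2404.05397.
* [DJM] K. De Commer, G. Janssens, W. Malfait, *Haar measure for totally positive split real semisimple quantum groups of classical type*, arXiv:2610.13213.
* [DM] K. De Commer, M. Matassa, *Quantum flag manifolds, quantum symmetric spaces and their associated universal K-matrices*, Adv. Math. 366 (2020); arXiv:1809.08471.
* [DSSV] K. De Commer, G. Schrader, A. Shapiro, C. Voigt, preprint (2025) on the quantization of $SL_N^+(\mathbb R)$, as described in the introduction of [DJM].
* [FY] R. Fioresi, R. Yuncken, *Quantized semisimple Lie groups*, arXiv:2403.17180.
* [Gr] W. Groenevelt, *Quantum analogs of tensor product representations of $\mathfrak{su}(1,1)$*, SIGMA 7 (2011), 077.
* [HLT] T. Hodges, T. Levasseur, M. Toro, *Algebraic structure of multi-parameter quantum groups*, Adv. Math. 126 (1997).
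* [Jo] A. Joseph, *Quantum Groups and Their Primitive Ideals*, Springer, 1995.
* [KK] E. Koelink, J. Kustermans, *A locally compact quantum group analogue of the normalizer of $SU(1,1)$ in $SL(2,\mathbb C)$*, Comm. Math. Phys. 233 (2003).
* [KV] J. Kustermans, S. Vaes, *Locally compact quantum groups in the von Neumann algebraic setting*, Math. Scand. 92 (2003).
* [Le] F. Lesieur, *Measured quantum groupoids*, Mém. Soc. Math. Fr. 109 (2007).
* [LS] S. Levendorskii, Y. Soibelman, *Algebras of functions on compact quantum groups, Schubert cells and quantum tori*, Comm. Math. Phys. 139 (1991).
* [PW] P. Podleś, S. L. Woronowicz, *Quantum deformation of Lorentz group*, Comm. Math. Phys. 130 (1990).
* [Re] N. Reshetikhin, *Multiparameter quantum groups and twisted quasitriangular Hopf algebras*, Lett. Math. Phys. 20 (1990).
* [RY] N. Reshetikhin, M. Yakimov, *Quantum invariant measures*, Comm. Math. Phys. 224 (2001).
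* [Wo] S. L. Woronowicz, *Unbounded elements affiliated with C\*-algebras and non-compact quantum groups*, Comm. Math. Phys. 136 (1991).
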